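\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbf A}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bM}{\mathbf M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Real eigenvalues of noncommutative polynomials\\ in real Gaussian matrices}
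\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A real Ginibre matrix of size $N$ has about $\sqrt{2N/\pi}$ real eigenvalues, and similar asymptotics are known for products of such matrices, where the joint eigenvalue density is explicit. We prove a law of large numbers on the scale $\sqrt N$ for the real eigenvalues of every nonconstant noncommutative polynomial in independent real Ginibre matrices, and of a large class of rational functions and linear pencils. For a polynomial that is not composite the limiting density is $\sqrt{\rho/2}$, where $\rho$ is the density of the Brown measure. This establishes for these ensembles the square root relation predicted by Tarnowski and determines the constant in it. The proof combines linearization, a variational form of the matrix Dyson equation, and a Kac--Rice formula for a pair of left and right resolvent vectors.
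\end{abstract}

\section{Introduction and results}

The spectrum of a real non-symmetric random matrix has two components. Most eigenvalues come in conjugate pairs and fill a region of the plane, while a vanishing fraction lies exactly on the real axis. Edelman, Kostlan and Shub \cite{EKS} showed that an $N\times N$ matrix with independent real Gaussian entries of mean zero and variance $1/N$, a \emph{real Ginibre matrix}, has on average $(1+o(1))\sqrt{2N/\pi}$ real eigenvalues, spread uniformly over $[-1,1]$. The eigenvalues of this ensemble form a Pfaffian point process \cite{FN,BS}, and their local statistics persist for other matrices with independent entries \cite{TV,Osman}.

For functions of several random matrices the real spectrum has been computed in integrable cases. These include the ratio of two Ginibre matrices \cite{EKS}, products of Ginibre matrices \cite{FI,Simm,FS}, and products of truncated orthogonal matrices \cite{LMS}. Tarnowski \cite{Tar} observed that in all these examples the density $\varrho$ of real eigenvalues and the density $\rho$ of complex eigenvalues are related by
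\begin{equation}\label{eq:tar}
\varrho(x)\ \propto\ \sqrt{\rho(x)},\qquad x\in\RR .
\end{equation}
He gave a heuristic derivation of \eqref{eq:tar} for orthogonally invariant ensembles and posed a rigorous proof as an open problem. The heuristic leaves the constant, and hence the number of real eigenvalues, undetermined.

We consider an arbitrary noncommutative polynomial $f$ in independent real Ginibre matrices. The natural candidate for $\rho$ is the density of the Brown measure of $f$ evaluated at free circular elements; see \cite{CGH,Han} for convergence to this measure. Such global laws cannot detect a set of $\sqrt N$ eigenvalues, and no joint eigenvalue density is available. To our knowledge, even the order of magnitude of the number of real eigenvalues of the commutator $X_1X_2-X_2X_1$ was not known.

We prove that this number is $(c_f+o(1))\sqrt N$ with $0<c_f<\infty$ for every nonconstant $f$. Unless $f$ is a nonlinear polynomial in another polynomial, \eqref{eq:tar} holds with the universal constant $1/\sqrt2$. The remaining polynomials reduce to this case. For the commutator we find
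\begin{equation}\label{eq:comm}
c_f=\sqrt{\frac2\pi}\int_0^{\sqrt2}\frac{dx}{(1+4x^2)^{1/4}}\approx0.877 .
\end{equation}

The partial Schur decomposition, on which \cite{EKS,Fyo18,Osman} rest, is not suited to this problem, because an eigenvector of $f(X)$ is not an eigenvector of the individual matrices $X_i$. We instead linearize $x-f$ to a block matrix $L(x)$, as in \cite{HT,HMS}, and count the real poles of $\langle b',L(x)^{-1}b\rangle$ for Gaussian vectors $b,b'$. The joint density of $L^{-1}b$ and $(L^T)^{-1}b'$ contains the square of $\det L$, and not its absolute value, so it reduces to a finite dimensional integral. Its normalization is fixed by the total mass, so no Hessian has to be evaluated. A different Kac--Rice approach to non-Hermitian matrices was proposed by Fyodorov \cite{Fyo25}.

\subsection{Model and main theorems}

Let $X=(X_1,\dots,X_g)$ be independent $N\times N$ real Ginibre matrices, and let $c=(c_1,\dots,c_g)$ be free circular elements with trace $\tau$. We consider rational functions
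\begin{equation}\label{eq:real}
f=f(0)+u^T\Big(I-\sum_{i=1}^gK_ix_i\Big)^{-1}\sum_{i=1}^gv_ix_i
\end{equation}
in noncommuting variables $x_i$, with real matrices $K_i$ and real vectors $u,v_i$. We call $f$ \emph{admissible} if it has such a representation in which $1$ is not an eigenvalue of $\sum_iK_i\otimes K_i$.

Every real polynomial is admissible. Indeed, take basis vectors $e_w$ indexed by the nonempty words of length at most $\deg f$. Put $v_i=e_{x_i}$ and $K_ie_w=e_{x_iw}$, which is zero if the word is too long, and let $u$ be the vector of coefficients of $f$. Then $\sum_iK_i\otimes K_i$ is nilpotent.

A polynomial is \emph{composite} if $f=\gamma(f_0)$ for a polynomial $f_0$ and a univariate real polynomial $\gamma$ of degree at least two. Every nonconstant polynomial is $\gamma(f_0)$ for some $\gamma$ and some $f_0$ that is not composite. The \emph{Brown measure} of $f(c)$ is $\frac1{2\pi}\Delta_z\,\tau(\log|z-f(c)|)$.

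\begin{thm}[Real eigenvalues]\label{thm:main}
Let $f$ be a nonconstant admissible rational function.
\begin{itemize}
\item[(i)] There is a function $\varrho_f\ge0$ with $0<\int_\RR\varrho_f<\infty$ such that, for every bounded continuous $\psi:\RR\to\RR$,
\[
\frac1{\sqrt N}\sum_{x\in\operatorname{Spec}f(X)\cap\RR}\psi(x)\ \longrightarrow\ \int_\RR\psi(x)\varrho_f(x)\,dx\qquad\text{in }L^2(\PP).
\]
\item[(ii)] Suppose that $f$ is a polynomial and is not composite. Then the Brown measure of $f(c)$ has a real analytic density $\rho_f$ near every real point outside a finite set, and
\[
\varrho_f(x)=\sqrt{\rho_f(x)/2}.
\]
\item[(iii)] If $f=\gamma(f_0)$ is a composite polynomial, then $\varrho_f\,dx$ is the image of $\varrho_{f_0}dx$ under $\gamma$.
\end{itemize}
\end{thm}

The hypothesis in (ii) cannot be dropped. The matrix $X_1^2$ almost surely has no negative eigenvalue, although the corresponding Brown measure is rotation invariant.

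Theorem \ref{thm:main} follows from a result on linear pencils. To a tuple $\bA=(A_0,\dots,A_g)$ of complex $m\times m$ matrices we associate
\[
L(\bA):=A_0\otimes I_N+\sum_{i\ge1}A_i\otimes X_i,\qquad
\cS(P):=\sum_{i\ge1}A_iPA_i^*,\qquad \cS^*(Q):=\sum_{i\ge1}A_i^*QA_i .
\]
With $\mathbf L:=A_0\otimes1+\sum_iA_i\otimes c_i$ we define the potential
\[
\varphi(\bA):=(\Tr\otimes\,\tau)\log(\mathbf L^*\mathbf L)\in[-\infty,\infty).
\]
Let $\lambda(\bA)$ be the spectral radius of the map $P\mapsto A_0^{-1}\cS(P)(A_0^*)^{-1}$, with $\lambda(\bA)=\infty$ if $A_0$ is singular. A nonzero tuple is \emph{irreducible} if $\dim\sum_{i\ge0}A_iS>\dim S$ for every complex subspace $0\ne S\ne\CC^m$.

\begin{thm}[Real zeros of pencils]\label{thm:pencil}
Let $x\mapsto\bA(x)$ be a semialgebraic family of real tuples on an open interval $\mathcal I$. Assume that $\bA(x)$ is irreducible and $\lambda(\bA(x))\ne1$ for all but finitely many $x$. Then, near every $x\in\mathcal I$ outside a finite set, the family extends holomorphically and $z\mapsto\varphi(\bA(z))$ is real analytic. The function
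\[
\varrho(x):=\Big(\frac1{2\pi}\,\partial_z\partial_{\bar z}\varphi(\bA(z))\big|_{z=x}\Big)^{1/2}
\]
is integrable, and for every bounded continuous $\psi:\mathcal I\to\RR$,
\[
\frac1{\sqrt N}\sum_{x\in\mathcal I:\ \det L(\bA(x))=0}\psi(x)\ \longrightarrow\ \int_{\mathcal I}\psi(x)\varrho(x)\,dx\qquad\text{in }L^2(\PP).
\]
\end{thm}

Theorem \ref{thm:pencil} is proved in Section \ref{sec:pencil}, using two estimates on Gaussian determinants from Appendix \ref{app}. Theorem \ref{thm:main} is deduced in Section \ref{sec:rational}. In Section \ref{sec:examples} we evaluate the formulas in examples.

\begin{rem}
The proof uses Gaussian entries, and $f$ may not involve the transposes $X_i^T$. The condition $\lambda\ne1$ excludes families that stay on a spectral edge along a whole real interval. Admissibility is used only to guarantee this condition.
\end{rem}

\paragraph{Conventions.} We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the Hilbert--Schmidt norm and inner product of matrices and tuples. Positive constants $c,C$ are independent of $N$, which is always large. Zeros are counted without multiplicity. We use standard facts on semialgebraic functions \cite{BCR}: semialgebraic choice, piecewise analyticity, Puiseux expansions and the \L ojasiewicz inequality.

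\section{Proof of Theorem \ref{thm:pencil} for irreducible pencils}\label{sec:pencil}

\subsection{The Dyson equation and a variational formula}

We call $\bA$ and $G\bA G':=(GA_iG')_i$ \emph{equivalent} if $G,G'$ are invertible. For $P,T>0$ put
\[
F(P,T):=\log\det T-\log\det P+\Tr\big(T^{-1}A_0PA_0^*\big)-m .
\]
Passing to $G\bA G'$ preserves $\lambda$. It adds $2\log|\det GG'|$ to $\varphi$, and also to $F$ if $(P,T)$ is replaced by $(G'^{-1}P(G'^*)^{-1},GTG^*)$.

The matrices $R:=I-A_0A_0^*$ and $R':=I-A_0^*A_0$ have the same spectrum, and $RA_0=A_0R'$. We call $\bA$ \emph{balanced} if
\[
R>0,\qquad \cS(I)=I,\qquad \cS^*(R)=R' .
\]
We call it \emph{normalized} if it is balanced, or if $A_0=I$ and $\cS(I)\le I$. Normalized tuples form a bounded set.

Let $(p_b,v_b)$ and $(t_a,u_a)$ be orthonormal eigenpairs of $P$ and $T$. Put $h(y):=y-1-\log y$ and $\mathcal H_i:=\sum_{a,b}|\langle u_a,A_iv_b\rangle|^2h(p_b/t_a)\ge0$. Expanding $h$ gives
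\begin{align}
F(P,T)&=\|A_0\|^2-m+\Tr R\log T-\Tr R'\log P+\mathcal H_0,\label{eq:id1}\\
\Tr\big(\log T-\cS(\log P)\big)&=\sum_{i\ge1}\mathcal H_i+\Tr T^{-1}\big(T-\cS(P)\big)\qquad\text{if }\cS(I)=I.\label{eq:id2}
\end{align}

For a real tuple consider, for each real orthogonal projection $\Pi$ of rank $l\ge1$, the $\min(l+1,m)$-th largest singular value of $(A_0\Pi,\dots,A_g\Pi)$. Let $\delta(\bA)$ be the minimum of these numbers and $1$. It is positive if $\bA$ is irreducible.

Let $P$ and $T\ge\cS(P)$ be real, and order the eigenvalues of $P$ decreasingly. Then the $(l+1)$-th eigenvalue of $T+A_0PA_0^T$ is at least $\delta^2p_l$, and the first one is at least $\max(\|T\|_\op,\delta^2p_1)$. Therefore
\begin{equation}\label{eq:coer}
e^{F(P,T)+m}\ \ge\ \frac{\det(T+A_0PA_0^T)}{\det P}\ \ge\ \delta^{2m}\max(\|T\|_\op,\|P\|_\op)\,\|P^{-1}\|_\op .
\end{equation}

\begin{lem}[Basic properties of the potential]\label{lem:pot}\leavevmode
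\begin{itemize}
\item[(i)] $\varphi(\bA)=\inf\{F(P,T):P,T>0,\ T\ge\cS(P)\}$.
\item[(ii)] If $\bA$ is normalized, then $\varphi(\bA)=F(I,I)=\|A_0\|^2-m$. If $\lambda(\bA)<1$, then $\bA$ is equivalent to a normalized tuple with $A_0=I$, and $\varphi(\bA)=\log|\det A_0|^2$.
\item[(iii)] $\EE|\det L(\bA)|^2\le N^Ce^{N\varphi(\bA)}$ for every tuple, with $C$ depending only on $m$.
\item[(iv)] A real irreducible tuple with $\lambda(\bA)>1$ is equivalent over $\RR$ to a balanced one.
\end{itemize}
\end{lem}

For $A_0=0$, part (i) corresponds to the capacity formula of Mai and Speicher \cite{MS}.

\begin{proof}
For $\varepsilon>0$ let
\[
P_\varepsilon:=\varepsilon(\mathrm{id}\otimes\tau)(\mathbf L^*\mathbf L+\varepsilon^2)^{-1},\quad Q_\varepsilon:=\varepsilon(\mathrm{id}\otimes\tau)(\mathbf L\mathbf L^*+\varepsilon^2)^{-1},\quad T_\varepsilon:=\varepsilon+\cS(P_\varepsilon).
\]
The matrix Dyson equation \cite{HT,HRS} for the Hermitization of $\mathbf L$ states that
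\[
\begin{pmatrix}T_\varepsilon&A_0\\-A_0^*&\varepsilon+\cS^*(Q_\varepsilon)\end{pmatrix}^{-1}=\begin{pmatrix}Q_\varepsilon&*\\ *&P_\varepsilon\end{pmatrix}.
\]
By the Schur complement formula, the tuple $\bA^\varepsilon:=T_\varepsilon^{-1/2}\bA P_\varepsilon^{1/2}$ satisfies
\begin{equation}\label{eq:sub}
R=T_\varepsilon^{1/2}Q_\varepsilon T_\varepsilon^{1/2}>0,\qquad I-\cS(I)=\varepsilon T_\varepsilon^{-1},\qquad R'-\cS^*(R)=\varepsilon P_\varepsilon ,
\end{equation}
where $R,R',\cS$ refer to $\bA^\varepsilon$.

Under this equivalence the pair $(P,\varepsilon+\cS(P))$ becomes $(\hat P,\hat T)$, with $\hat P=P_\varepsilon^{-1/2}PP_\varepsilon^{-1/2}$ and $\hat T=\cS(\hat P)+I-\cS(I)$. The operator Jensen inequality gives $\log\hat T\ge\cS(\log\hat P)$. By \eqref{eq:id1} and \eqref{eq:sub},
\[
F(P,\varepsilon+\cS(P))-F(P_\varepsilon,T_\varepsilon)\ \ge\ -\varepsilon\Tr P_\varepsilon\log\hat P\ \ge\ \varepsilon\Tr P_\varepsilon-\varepsilon\Tr P .
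\]
So $P_\varepsilon$ minimizes $F(P,\varepsilon+\cS(P))+\varepsilon\Tr P$. The derivative of the minimum in $\varepsilon$ equals the partial derivative, which is $\Tr Q_\varepsilon+\Tr P_\varepsilon$. This is also the derivative of $\varphi_\varepsilon:=(\Tr\otimes\,\tau)\log(\mathbf L^*\mathbf L+\varepsilon^2)$. Both functions are $2m\log\varepsilon+o(1)$ as $\varepsilon\to\infty$, so they agree. Rescaling $P$ we obtain
\[
\varphi_\varepsilon=F(P_\varepsilon,T_\varepsilon)+\varepsilon\Tr P_\varepsilon=\min_{P>0}\big[F(P,I+\cS(P))+\varepsilon^2\Tr P\big].
\]
Hence $\varphi=\inf_PF(P,I+\cS(P))$. By equivalence we may replace $I$ with any positive definite matrix, and (i) follows by continuity. Lemma \ref{lem:upper} applied to $\bA^\varepsilon$ gives $\EE|\det L(\bA)|^2\le N^Ce^{NF(P_\varepsilon,T_\varepsilon)}\le N^Ce^{N\varphi_\varepsilon}$, which proves (iii).

For a normalized tuple and $T\ge\cS(P)$, formula \eqref{eq:id1} gives $F(P,T)\ge F(I,I)$. Here we use $\log T\ge\cS(\log P)$ in the balanced case and $R=R'=0$ in the other case. If $\lambda<1$, first make $A_0=I$ and then conjugate by the square root of $\sum_{n\ge0}\cS^n(I)$. This proves (ii).

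For (iv), note that $P_\varepsilon$ and $T_\varepsilon$ are real. By \eqref{eq:coer} we have $\varphi>-\infty$, so $\mathbf L$ has no kernel and $\varepsilon P_\varepsilon,\varepsilon Q_\varepsilon\to0$. Divide $P_\varepsilon$ and $T_\varepsilon$ by $\|P_\varepsilon\|_\op$, which does not change $\bA^\varepsilon$. Since $F(P_\varepsilon,T_\varepsilon)\le\varphi_1$, the rescaled $P_\varepsilon^{-1}$ and $T_\varepsilon$ are bounded by \eqref{eq:coer}. So is $T_\varepsilon^{-1}$, because $2T_\varepsilon\ge\sum_{i\ge0}A_iP_\varepsilon A_i^T$ by \eqref{eq:sub}.

Thus a subsequence of $\bA^\varepsilon$ converges to a tuple equivalent to $\bA$. It satisfies $R\ge0$, $\cS(I)\le I$, $\cS^*(R)=R'$ and $\Tr R(I-\cS(I))=0$. Each of its matrices maps $\ker R'$ into $\ker R$, so irreducibility forces $R>0$ or $R=0$. In the first case the tuple is balanced. In the second case $A_0$ is orthogonal and $\lambda\le1$, which is excluded.
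\end{proof}

\subsection{A priori bound on the number of zeros}

\begin{lem}\label{lem:lower}
Let $\bA$ be real and normalized with $\delta(\bA)\ge N^{-a}$. There is $C=C(a,m,g)$ such that $\PP\big(\det L(\bA)^2\le N^{-C}e^{N\varphi(\bA)}\big)\le N^{-10}$.
\end{lem}

\begin{proof}
We let $L=L(\bA)$ act on $V\in\RR^{N\times m}$ by $LV=VA_0^T+\sum_iX_iVA_i^T$. Write $\det(L^TL+\varepsilon^2)^{-1/2}$ as a Gaussian integral over $V$, take the expectation, and pass to $P=V^TV$. This gives
\[
\EE\det(L^TL+\varepsilon^2)^{-1/2}=\frac{\int\exp\big(-\frac N2[F(P,I+\cS(P))+\varepsilon^2\Tr P]\big)\,d\mu(P)}{\int\exp\big(-\frac N2[\Tr P-\log\det P-m]\big)\,d\mu(P)},
\]
where $d\mu=(\det P)^{-(m+1)/2}dP$. The denominator is at least $N^{-C}$.

In the numerator use $e^{-NF/2}\le e^{-(N/2-m^2)\varphi}e^{-m^2F}$ and $-m\le\varphi\le0$. By \eqref{eq:coer},
\[
e^{-F}\le C\delta^{-2m}\min(1,\|P\|_\op)\big/\big(\|P\|_\op\|P^{-1}\|_\op\big).
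\]
The power $m^2$ of this bound makes the integral over $P/\Tr P$ finite, and the integral over $\Tr P$ contributes at most $C\log(2/\varepsilon)$. For $\varepsilon=e^{-N^2}$ the expectation is therefore at most $N^Ce^{-N\varphi/2}$.

With probability at least $1-e^{-N}$ we have $\|L\|_\op\le C$, and then $\det(L^TL+\varepsilon^2)\le\det L^2+\varepsilon^2C^N$. Markov's inequality finishes the proof.
\end{proof}

An \emph{arc} is a family $\bA(t)$ that is holomorphic near $[0,1]$, real and semialgebraic on $[0,1]$, and irreducible and normalized on $(0,1]$. For an interval $\mathcal J\subset[0,1]$ let $\cN(\mathcal J)$ be the number of zeros of $\det L(\bA(t))$ in $\mathcal J$.

\begin{lem}\label{lem:apriori}
For every arc the following holds.
\begin{itemize}
\item[(i)] Almost surely $\cN([0,1])\le CN$. With probability at least $1-N^{-5}$, all intervals satisfy $\cN(\mathcal J)\le C(1+\sqrt N|\mathcal J|)\log N$.
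\item[(ii)] If $A_0(t)=I$ and $\lambda(\bA(t))<1$ on $(0,1]$, then $\cN([0,1])/\sqrt N\to0$ in $L^2$.
\end{itemize}
\end{lem}

\begin{proof}
The determinant is a polynomial of degree $mN$ restricted to a fixed algebraic curve. By Lemma \ref{lem:lower} it is almost surely not identically zero, so B\'ezout's theorem gives the first bound.

Fix $t\in(0,1]$. By Lemma \ref{lem:pot},
\begin{equation}\label{eq:maj}
\varphi(\bA(z))\le F_{\bA(z)}\big(I,\ I-\cS_{\bA(t)}(I)+\cS_{\bA(z)}(I)\big),\qquad|z-t|\le c,
\end{equation}
with equality at $z=t$. The right-hand side has second derivatives bounded uniformly in $t$. Now use Lemma \ref{lem:pot}(iii), concavity of the logarithm and Markov's inequality. With probability at least $1-N^{-10}$, the mean of $\log|\det L(\bA(z))|^2$ over the circle $|z-t|=2\eta$ is at most $N\varphi(\bA(t))+CN\eta^2+C\log N$.

By the \L ojasiewicz inequality $\delta(\bA(t))\ge ct^C$, so Lemma \ref{lem:lower} applies at the centre if $t\ge N^{-1/2}$. Jensen's formula then bounds the number of zeros in $|z-t|\le\eta$ by $C(N\eta^2+\log N)$. Taking $\eta=N^{-1/2}$ and $t=\eta,2\eta,\dots$ proves (i).

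In case (ii) the matrix $P=\sum_n\cS^n(I)$ is semialgebraic in $t$, so its norm is at most $Ct^{-C}$. Since $\cS(P)=P-I$, we have $\lambda(\bA(z))<1$ for $|z-t|\le ct^C$. On this disc $\varphi$ is harmonic, so the term $N\eta^2$ can be dropped. Hence $[(\log N)^{-3},1]$ contains at most $(\log N)^C$ zeros with probability at least $1-N^{-5}$. The remaining interval is covered by (i).
\end{proof}

\subsection{Stability at a balanced tuple}\label{sec:stab}

In order to treat the mean and the variance together, we now let $k\in\{1,2\}$ and $\bA=\bigoplus_{j\le k}\bA^{(j)}$. The $\bA^{(j)}$ are real, balanced, irreducible and pairwise inequivalent tuples of size $m$. Then $\bA$ is balanced of size $M=km$. Let $I_j$ be the projection on the $j$-th block, let $\cC$ be the span of the $I_j$, and put $r_j:=\Tr I_jR$.

Suppose that $Y'A_i^{(j)}=A_i^{(l)}Y$ for all $i\ge0$. If $Y$ were nonzero and singular, irreducibility would give both $\dim\ker Y'>\dim\ker Y$ and $\operatorname{rank}Y'>\operatorname{rank}Y$, which is impossible. As in Schur's lemma, it follows that $Y'\bA=\bA Y$ only if $Y=Y'\in\cC$. Let $\kappa\in(0,1]$ be the largest number such that $R\ge\kappa$ and
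\begin{equation}\label{eq:gap}
\|Y'\bA-\bA Y\|^2\ \ge\ \kappa\min_{Y_0\in\cC}\big(\|Y-Y_0\|^2+\|Y'-Y_0\|^2\big)\qquad\text{for all }Y,Y'.
\end{equation}
The \emph{transposed tuple} $\tilde\bA:=(R'^{-1/2}A_i^TR^{1/2})_i$ is also balanced, and its constant is at least $\kappa^3$.

\begin{lem}\label{lem:stab}
Let $P>0$ satisfy $\Tr I_jP=m$ for all $j$. Let $T\ge\cS(P)$ and $\ell:=\|\log P\|+\|\log T\|$. Then
\[
F(P,T)-F(I,I)\ \ge\ \frac{c\kappa^2\ell^2}{1+\ell}+\kappa\Tr T^{-1}\big(T-\cS(P)\big).
\]
\end{lem}

\begin{proof}
We have $\Tr R\log T-\Tr R'\log P=\Tr R(\log T-\cS(\log P))$, and the matrix in the bracket is nonnegative. Moreover $\mathcal H_i\ge c\|(\log T)A_i-A_i\log P\|^2/(1+\ell)$. By \eqref{eq:id1}, \eqref{eq:id2} and \eqref{eq:gap} it remains to show that $\|\log P\|\le Cd$, where $d:=\dist(\log P,\cC)$.

Let $\sum_jy_jI_j$ be the projection of $\log P$ on $\cC$. Then $y_j\le0$ by Jensen's inequality. For $0<p\le M$, convexity of the exponential gives $|p-e^{y_j}|\le C|\log p-y_j|/(1+|y_j|)$. Hence
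\[
m(1-e^{y_j})=\Tr I_j(P-e^{y_j})\le Cd/(1+|y_j|).
\]
Since $(1-e^{y_j})(1+|y_j|)\ge|y_j|$, we get $|y_j|\le Cd$.
\end{proof}

For real tuples $\bZ=(Z_0,\dots,Z_g)$ define
\[
\cT\bZ:=\Big(\sum_{i\ge0}Z_iA_i^T,\ \sum_{i\ge0}A_i^TZ_i\Big),\qquad
\|\bZ\|_*^2:=\|Z_0\|^2+\sum_{i\ge1}\big\|R^{-1/2}(Z_i+Z_0A_0^TA_i)\big\|^2 .
\]
The orthogonal complement of $\cK:=\ker\cT$ consists of the tuples $Y'\bA-\bA Y$. By \eqref{eq:gap}, the range of $\cT$ is $\{(S,S'):\Tr I_jS=\Tr I_jS'\text{ for all }j\}$, and $\|\cT\bZ\|^2\ge\kappa\|\bZ\|^2$ on $\cK^\perp$.

\begin{lem}[The Laplacian as a variance]\label{lem:var}
Let $k=1$. Then $\varphi$ is real analytic near $\bA$. If $\bZ$ is a standard Gaussian vector in $(\cK,\|\cdot\|_*)$ and $\bJ$ is a real tuple, then
\[
s(\bA,\bJ)^2:=\EE\langle\bJ,\bZ\rangle^2=\partial_z\partial_{\bar z}\varphi(\bA+z\bJ)\big|_{z=0}.
\]
In particular, this number vanishes if and only if $\bJ\in\cK^\perp$.
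\end{lem}

\begin{proof}
The function $F_0(P):=F(P,\cS(P))$ is scale invariant. With $T=\cS(P)$ its gradient is
\[
\nabla F_0=\cS^*\big(T^{-1}-T^{-1}A_0PA_0^*T^{-1}\big)-P^{-1}+A_0^*T^{-1}A_0 .
\]
By Lemma \ref{lem:stab} it has a nondegenerate minimum at $I$ on the Hermitian matrices of trace $m$. So for nearby complex tuples $\bA'$ it has a critical point $P$ that depends analytically on $\bA'$. The equation $\nabla F_0=0$ says that $T^{-1/2}\bA'P^{1/2}$ is balanced. By Lemma \ref{lem:pot}(ii) the critical value is $\varphi(\bA')$, which is therefore analytic.

Neither side of the asserted identity changes if we add $Y'\bA-\bA Y$ to $\bJ$. For the right-hand side this holds because passing to $e^{zY'}(\bA+z\bJ)e^{-zY}$ adds a harmonic function to $\varphi$.

Let $\mathbf W\in\cK$ represent the functional $\langle\bJ,\cdot\rangle$ in the inner product of $\|\cdot\|_*$. The tuple with entries $W_0$ and $R^{-1}(W_i+W_0A_0^TA_i)$, $i\ge1$, defines the same functional on $\cK$. We may therefore assume that it equals $\bJ$. Then $\cT\mathbf W=0$ reads
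\[
\sum_{i\ge1}J_iA_i^T=0,\qquad A_0^TJ_0+\sum_{i\ge1}A_i^TRJ_i-\cS^*(J_0A_0^T)=0 .
\]
By the first equation, $\cS_{\bA+z\bJ}(I)=I+|z|^2\sum_{i\ge1}J_iJ_i^T$. The second equation then says that $\partial_z\nabla F_0(I)=0$ at $z=0$. So the critical point is $I+O(|z|^2)$, and $\varphi=F_0(I)+O(|z|^4)$. Hence
\[
\partial_z\partial_{\bar z}\varphi=\|J_0\|^2+\sum_{i\ge1}\Tr RJ_iJ_i^T=\|\mathbf W\|_*^2 ,
\]
which is the variance of $\langle\bJ,\bZ\rangle$.
\end{proof}

\subsection{Joint law of the left and right resolvent vectors}

We keep the setting of Section \ref{sec:stab} and write $L=L(\bA)$. Let $b,b'\in\RR^{N\times M}$ be independent of $X$, with independent centred Gaussian entries of variance $N^{-2}$. Put
\[
\mathsf V:=L^{-1}b,\qquad \mathsf U:=(L^T)^{-1}b' .
\]
Denote their blocks by $\mathsf V_j,\mathsf U_j\in\RR^{N\times m}$. For real tuples $\bJ^{(j)}$ of size $m$ define
\[
\sigma_j:=N\langle\mathsf U_j,L(\bA^{(j)})\mathsf V_j\rangle,\qquad\theta_j:=\sqrt N\langle\mathsf U_j,L(\bJ^{(j)})\mathsf V_j\rangle .
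\]

\begin{prop}\label{prop:KR}
Fix $a>0$, and assume $\kappa\ge(\log N)^{-a}$ and $\|\bJ^{(j)}\|\le a$. Then, uniformly in these data and in $\Lambda\ge1$,
\[
\EE\prod_{j\le k}\frac{\Lambda|\theta_j|}{2\sigma_j^2}\,\mathbf 1(|\sigma_j|\ge\Lambda)=\prod_{j\le k}\frac{s(\bA^{(j)},\bJ^{(j)})}{\sqrt{2\pi}}+O(N^{-1/5}).
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:border} we have $\EE\det L^2>0$, so $L$ is almost surely invertible. Below, $c_N$ denotes positive numbers that do not depend on the integration variables.

\medskip\noindent\emph{Step 1: An exact formula.} The joint law of $(X,\mathsf U,\mathsf V)$ is
\begin{equation}\label{eq:joint}
c_N\det L^2\,\exp\Big(-\frac{N^2}2\|L\mathsf V\|^2-\frac{N^2}2\|L^T\mathsf U\|^2\Big)\,\PP(dX)\,d\mathsf U\,d\mathsf V .
\end{equation}
Write $\mathsf V=VD^{-1/2}$ and $\mathsf U=UD'^{-1/2}$, with $D=\sum_jp_j^{-1}I_j$ and $D'=\sum_jq_j^{-1}I_j$. Set
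\[
P:=V^TV,\quad Q:=U^TU,\quad Z_0:=U^TV,\quad Z_i:=U^TX_iV,\quad Q_\perp:=Q-Z_0P^{-1}Z_0^T .
\]
The scalars $p_j,q_j>0$ are fixed by the conditions $\Tr I_jP=\Tr I_jR^{-1}Q_\perp=m$. On rotation invariant functions,
\[
d\mathsf U\,d\mathsf V=c_N(\det P\det Q_\perp)^{(N-2M-1)/2}\prod_j(p_jq_j)^{mN/2-1}\,dP\,dQ_\perp\,dZ_0\,dp\,dq .
\]
Put $\beta:=NU^Tb$ and $\beta':=Nb'^TV$. Then
\begin{equation}\label{eq:lin}
\cT\bZ=N^{-1}(\beta D^{1/2},D'^{1/2}\beta'),\qquad\sigma_j=\sqrt{q_j}\Tr I_j\beta=\sqrt{p_j}\Tr I_j\beta',
\end{equation}
and $\theta_j=\sqrt{Np_jq_j}\,\langle\bJ^{(j)},\bZ\rangle$, where $\bJ^{(j)}$ is placed in the $j$-th diagonal block.

For fixed $U,V$ let $\Pi_U,\Pi_V$ be the projections on their column spaces. They split each $X_i$ into four independent blocks. The block $\Pi_UX_i\Pi_V$ is described by $Z_i$, whose density is
\[
c_N(\det P\det Q)^{-M/2}\exp\big(-\tfrac N2\|Q^{-1/2}Z_iP^{-1/2}\|^2\big).
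\]
The exponential in \eqref{eq:joint} is a product of three factors. The first is $\exp(-\frac12\|Q^{-1/2}\beta\|^2-\frac12\|\beta'P^{-1/2}\|^2)$. The second depends only on the matrices $\Pi_U^\perp X_iV$, and the third only on the $\Pi_V^\perp X_i^TU$. With
\[
T:=\cS(P)+D/N,\qquad T':=\cS^*(Q)+D'/N,
\]
the expectations of the last two factors, computed row by row, are
\begin{gather*}
c_N\Big(\frac{\det D}{\det T}\Big)^{\frac{N-M}2}\exp\Big(-\frac N2\Tr T^{-1}A_0(P-Z_0^TQ^{-1}Z_0)A_0^T\Big),\\
c_N\Big(\frac{\det D'}{\det T'}\Big)^{\frac{N-M}2}\exp\Big(-\frac N2\Tr T'^{-1}A_0^TQ_\perp A_0\Big).
\end{gather*}
Let $\mathbf E$ be the expectation over $X$ for fixed $Z_i$, under the Gaussian law tilted by these two factors.

Let $\bZ^\circ$ be the orthogonal projection of $\bZ$ on $\cK$, and let $\beta^\circ,\beta'^\circ$ be the projections of $\beta,\beta'$ on $\cC^\perp$. By \eqref{eq:lin} and the description of the range of $\cT$,
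\[
d\bZ=c_N\prod_j(p_jq_j)^{-mM/2}\,d\bZ^\circ\,d\beta^\circ\,d\beta'^\circ\,d\sigma .
\]
We multiply all these factors and complete the square in $(Z_i,\beta)$, using the first component of the identity for $\cT\bZ$. The result is that $(P,Q_\perp,p,q,\sigma,\bZ^\circ,\beta^\circ,\beta'^\circ)$ has the density
\begin{equation}\label{eq:w}
w=c_N\,\mathcal P\,\frac{\mathbf E\det L^2}{\prod_jp_jq_j}\,\exp\Big(-\frac N2(\Phi+\Phi')-\frac12\mathcal Q\Big).
\end{equation}
Here $\mathcal P$ is a product of fixed powers of the determinants of $P,Q,Q_\perp,T,T'$, and
\begin{align*}
\Phi&:=F_\bA(P,T)-F_\bA(I,I),\qquad \Phi':=F_{\tilde\bA}(\tilde Q,\tilde T)-F_{\tilde\bA}(I,I),\\
\mathcal Q&:=N\sum_{i\ge1}\|Q^{-1/2}(Z_i+Z_0A_0^TT^{-1}A_iP)P^{-1/2}\|^2\\
&\qquad+\|Q^{-1/2}(\beta-Z_0A_0^TT^{-1}D^{1/2})\|^2+\|\beta'P^{-1/2}\|^2,
\end{align*}
with $\tilde Q:=R^{-1/2}Q_\perp R^{-1/2}$ and $\tilde T:=R'^{-1/2}T'R'^{-1/2}$.

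We measure the distance from the saddle point by
\begin{align*}
\ell&:=\|\log P\|+\|\log T\|+\|\log\tilde Q\|+\|\log\tilde T\|,\\
\Xi&:=N\|\bZ^\circ\|^2+\|\beta\|^2+\|\beta'\|^2+\Tr D+\Tr D' .
\end{align*}
Let $\mathcal G:=\{\ell\le N^{-2/5},\ \Xi\le N^{1/100}\}$, and let $\Theta$ stand for any quantity of the form $C\kappa^{-C}e^{C\ell}$. Note that $Q_\perp\le Q$ and $\Tr Q=\Tr\cS^*(Q)\le\Tr T'$. So the matrices $P,Q,Q_\perp,T,T'$ and their inverses are bounded by $\Theta$. By \eqref{eq:lin} we also have $\|\bZ-\bZ^\circ\|\le C\kappa^{-1/2}\Xi/N$.

\medskip\noindent\emph{Step 2: The determinant.} Let $\mathcal E$ be the span of the $2M$ columns of $U$ and $V$. We write $L$ as a matrix $B$, using an orthonormal basis of $\mathcal E^\perp$ and the following vectors in $\mathcal E\otimes\RR^M$.
\begin{itemize}
\item For the columns we use $VY$ with $Y\perp\cC$, all $UY'$, and the $k$ special vectors $\sqrt{Np_j}\,VI_j$.
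\item For the rows we use all $VY'$, the $UY$ with $Y\perp\cC$, and the $k$ special vectors $\sqrt{Nq_j}\,UI_j$.
\end{itemize}
Here $Y$ and $Y'$ run through orthonormal bases whose elements are supported in a single block of columns. Then
\[
\det B^2=\det L^2\,(\det P\det Q_\perp)^{2M}\prod_jN^2p_jq_j .
\]
The special columns are $\sqrt Nb_j$, the special rows are $\sqrt Nb'_j$, and they meet in the entry $\sigma_j$.

Under $\mathbf E$ the matrices $\Pi_U^\perp X_iV$ and $\Pi_U^\perp b$ have the means
\[
-\Pi_U^\perp VA_0^TT^{-1}A_iP\qquad\text{and}\qquad N^{-1}\Pi_U^\perp VA_0^TT^{-1}D^{1/2}.
\]
In an orthonormal basis their centred rows are independent and identically distributed. Their law is that of independent Gaussian rows $\xi_i$ and $\xi$, with covariances $P/N$ and $I/N^2$, conditioned on $\sum_i\xi_iA_i^T=\xi D^{1/2}$. The same description, transposed, holds for $\Pi_V^\perp X_i^TU$ and $\Pi_V^\perp b'$.

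Hence, conditionally on its $\mathcal E\times\mathcal E$ corner $W$, the matrix $B$ is as in Lemma \ref{lem:border}, with $n=N-2M$ and $v\le\Theta$. The entries of $W$ other than the $\sigma_j$ are Gaussian, with means at most $\Theta(1+\Xi)$ and variances at most $\Theta/N$. So $H:=\mathbf E\det B^2/\mathcal D_N$ satisfies
\begin{equation}\label{eq:Hcrude}
H\le\Theta(1+\Xi)^C\prod_j(1+\sigma_j^2).
\end{equation}

On $\mathcal G$ we may compute $W$, and the matrices $\Sigma,\Sigma'$ of Lemma \ref{lem:border}, at
\[
P=T=I,\quad Q=R,\quad T'=R',\quad \bZ=0,\quad D=D'=0,
\]
keeping the entries $\sigma_j$. The errors are $O(\kappa^{-C}N^{-2/5})$ in every $L^p(\mathbf E)$. At this point $W,\Sigma,\Sigma'$ split into three groups. We describe them by their quadratic and bilinear forms.
\begin{itemize}
\item Rows $VY'$ and columns $VY$. Here
\[
\Sigma=\|Y'\|^2,\quad W=\langle Y',YA_0^T-A_0^T\cS(Y)\rangle,\quad\Sigma'=\sum_{i\ge1}\|(YA_i^T-A_i^T\cS(Y))R^{1/2}\|^2 .
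\]
\item Rows $UY$ and columns $UY'$. With $Y'':=R'^{-1}\cS^*(RY)$,
\[
\Sigma=\sum_{i\ge1}\|R^{1/2}(YA_i-A_iY'')\|^2,\quad W=\langle R(YA_0-A_0Y''),Y'\rangle,\quad\Sigma'=\|R^{1/2}Y'R'^{1/2}\|^2 .
\]
\item The $j$-th special row and column. Here $\Sigma=m$, $W=\sigma_j$ and $\Sigma'=r_j$.
\end{itemize}
The first group contributes $\det(\Sigma'+W^TW)$, and the second contributes $\det\Sigma'\det(\Sigma+W\Sigma'^{-1}W^T)$. Since $Y\perp\cC$, both are at least $\kappa^C$ by \eqref{eq:gap}. Thus there is a constant $c_*\ge\kappa^C$ such that
\begin{equation}\label{eq:Hfine}
H=c_*\big(1+O(N^{-1/4})\big)\prod_j(\sigma_j^2+mr_j)\qquad\text{on }\mathcal G .
\end{equation}

\medskip\noindent\emph{Step 3: The density on $\mathcal G$.} Let $\Phi_0(P)$ and $\Phi_0'(Q_\perp)$ be the values of $\Phi$ and $\Phi'$ at $T=\cS(P)$ and $T'=\cS^*(Q_\perp)$. At the saddle point, the gradient of $\Phi$ in $T$ is $R$ and the gradient of $\Phi'$ in $T'$ is $I$. Also $\Tr\cS^*(Y)=\Tr Y$. Therefore on $\mathcal G$, up to errors $O(N^{-1/4})$,
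\begin{align*}
N\Phi&=N\Phi_0+\sum_jr_j/p_j,\qquad N\Phi'=N\Phi_0'+N\|Z_0\|^2+\sum_jm/q_j,\\
N\|Z_0\|^2+\mathcal Q&=N\|\bZ^\circ\|_*^2+\|R^{-1/2}\beta\|^2+\|\beta'\|^2 .
\end{align*}
With \eqref{eq:w} and \eqref{eq:Hfine} this gives
\begin{equation}\label{eq:wfine}
w=c_N\big(1+O(N^{-1/4})\big)\,e^{-N(\Phi_0+\Phi_0')/2}\,w_\infty\qquad\text{on }\mathcal G,
\end{equation}
where
\[
w_\infty:=\exp\Big(-\frac{N\|\bZ^\circ\|_*^2+\|R^{-1/2}\beta\|^2+\|\beta'\|^2}2\Big)\prod_j\frac{\sigma_j^2+mr_j}{p_j^2q_j^2}\exp\Big(-\frac{r_j}{2p_j}-\frac m{2q_j}\Big).
\]

\medskip\noindent\emph{Step 4: The complement of $\mathcal G$.} Lemma \ref{lem:stab}, applied to $\bA$ and $\tilde\bA$, gives
\[
N(\Phi+\Phi')\ge c\kappa^CN\frac{\ell^2}{1+\ell}+\frac{\Tr D+\Tr D'+N\|Z_0\|^2}\Theta .
\]
Since $D\le NT$, the shifts in $\mathcal Q$ are controlled by $\Theta N\|Z_0\|^2$. Hence
\begin{equation}\label{eq:conf}
N(\Phi+\Phi')+\mathcal Q\ \ge\ c\kappa^CN\frac{\ell^2}{1+\ell}+\frac\Xi\Theta .
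\end{equation}
Let $\chi$ be either $1$ or $\prod_j\Lambda\sqrt{p_jq_j}\,\sigma_j^{-2}\mathbf 1(|\sigma_j|\ge\Lambda)$. By \eqref{eq:lin},
\[
C\,\Xi\ge N\|\bZ^\circ\|^2+\|\beta^\circ\|^2+\|\beta'^\circ\|^2+\sum_j(1+\sigma_j^2)(p_j^{-1}+q_j^{-1}).
\]
Integrating first over $p$ and $q$, we find for $0<\epsilon\le1$ that
\begin{equation}\label{eq:int}
\int\chi\,e^{-\epsilon\Xi}\prod_j\frac{1+\sigma_j^2}{p_j^2q_j^2}\ dp\,dq\,d\sigma\,d\bZ^\circ d\beta^\circ d\beta'^\circ\le C\epsilon^{-C},
\end{equation}
uniformly in $\Lambda$. The function in the proposition is at most $\Theta(1+\Xi)^C\chi$, and $(P,Q_\perp)$ ranges over a bounded set.

Cover the complement of $\mathcal G$ by the sets $\{l\le\ell\le l+1\}$ for $l\ge1$, the set $\{N^{-2/5}\le\ell\le1\}$, and the set $\{\ell\le1,\ \Xi\ge N^{1/100}\}$. On each of them use \eqref{eq:Hcrude}, \eqref{eq:conf} and \eqref{eq:int}. We find that the complement of $\mathcal G$ contributes at most $c_N\exp(-N^{1/200})$ to the total mass and to the expectation, with $c_N$ as in \eqref{eq:wfine}. By Lemma \ref{lem:stab} and \eqref{eq:int}, the same is true for the main term on the right-hand side of \eqref{eq:wfine}.

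On the other hand, the integral of this main term is at least $c_NN^{-C}$. So both contributions are negligible. Since $\int w=1$, we may compute the expectation under the probability density $w_\infty/\int w_\infty$, with $\bZ$ replaced by $\bZ^\circ$, at the cost of an error $O(N^{-1/5})$.

\medskip\noindent\emph{Step 5: The limit.} Under this density $\sqrt N\bZ^\circ$ is a standard Gaussian vector in $(\cK,\|\cdot\|_*)$, independent of the other variables. The space $\cK$ and its norm split into blocks. So the variables $\sqrt N\langle\bJ^{(j)},\bZ^\circ\rangle$ are independent centred Gaussians with standard deviations $s_j:=s(\bA^{(j)},\bJ^{(j)})$.

By \eqref{eq:lin}, integration over $\beta^\circ$ and $\beta'^\circ$ leaves a constant times
\[
\prod_j\frac{\sigma_j^2+mr_j}{p_j^2q_j^2}\exp\Big(-\frac{\sigma_j^2+mr_j}2\Big(\frac1{mp_j}+\frac1{r_jq_j}\Big)\Big).
\]
Thus $\sigma_j$ has the Cauchy density $\pi^{-1}\sqrt{mr_j}/(\sigma_j^2+mr_j)$. Given $\sigma_j$, the variables $1/p_j$ and $1/q_j$ are independent and exponential, and the mean of $\sqrt{p_jq_j}$ is $\pi(\sigma_j^2+mr_j)/(2\sqrt{mr_j})$. The $j$-th factor of the expectation is therefore
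\[
\frac\Lambda2\int_{|\sigma|\ge\Lambda}\frac{d\sigma}{2\sigma^2}\cdot s_j\sqrt{\frac2\pi}=\frac{s_j}{\sqrt{2\pi}} .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:pencil}}

\emph{Reduction to arcs.} By Lemma \ref{lem:pot}(ii),(iv) and semialgebraic choice, we may remove finitely many points from $\mathcal I$ and choose $G(x),G'(x)$ such that $G\bA G'$ is normalized and all three families are analytic. Since normalized tuples are bounded, they have Puiseux expansions without poles at the removed points and at the ends of $\mathcal I$.

After further subdivision, substitutions of the form $x=x_0\pm ct^n$ or $x=\pm ct^{-n}$ turn the family into finitely many arcs. These operations preserve the zeros and the measure $\varrho\,dx$. The analyticity of $\varphi$ follows from Lemmas \ref{lem:pot}(ii) and \ref{lem:var}. On an arc, $\varrho(t)$ is bounded by \eqref{eq:maj}, which gives integrability.

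It therefore suffices to prove, for each arc and each $u\in(0,1]$, that
\begin{equation}\label{eq:goal}
\cN([0,u])/\sqrt N\to\int_0^u\varrho(t)\,dt\qquad\text{in }L^2 .
\end{equation}
We can choose the subdivision so that on each arc one of the following three cases holds for all $t\in(0,1]$.

\medskip\noindent\emph{Case 1: $\lambda<1$ and $A_0=I$.} Then $\varrho=0$, and \eqref{eq:goal} follows from Lemma \ref{lem:apriori}(ii).

\medskip\noindent\emph{Case 2: $\bA(t)$ is balanced and $\dot\bA(t)\in\cK^\perp$.} Then $\varrho=0$ by Lemma \ref{lem:var}. Integrating $\dot\bA=Y'(t)\bA-\bA Y(t)$ shows that all $\bA(t)$ are equivalent. So almost surely there are no zeros in $(0,1]$.

\medskip\noindent\emph{Case 3: $\bA(t)$ is balanced and $\dot\bA(t)\notin\cK^\perp$.} Then no equivalence class contains an interval. So the pairs $(t_1,t_2)$ with equivalent tuples form a semialgebraic set of dimension at most one. Let $\Gamma$ be the union of its closure with the boundary of $[0,1]^2$. By the \L ojasiewicz inequality, the constant $\kappa$ of $\bA(t_1)\oplus\bA(t_2)$ is at least $c\dist((t_1,t_2),\Gamma)^C$. Likewise, the constant of $\bA(t)$ is at least $ct^C$.

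Let $\sigma(t):=N\langle b',L(\bA(t))^{-1}b\rangle$. Almost surely its poles are exactly the zeros of the determinant. Moreover $\dot\sigma=-\sqrt N\theta$ with $\bJ=\dot\bA(t)$. By the area formula,
\[
\frac\Lambda2\int_{-1/\Lambda}^{1/\Lambda}\#\{t\in\mathcal J:1/\sigma(t)=y\}\,dy=\sqrt N\int_{\mathcal J}\frac{\Lambda|\theta(t)|}{2\sigma(t)^2}\mathbf 1(|\sigma(t)|\ge\Lambda)\,dt .
\]
The left-hand side is at most $CN$ by B\'ezout's theorem. As $\Lambda\to\infty$ it tends almost surely to $\cN(\mathcal J)$, whatever the orders of the poles.

Divide $[0,u]$ into equal intervals of length about $\eta:=(\log N)^{-3}$. We use dominated convergence, Proposition \ref{prop:KR} and Lemma \ref{lem:var}, with independent pairs $(b,b')$ for the two factors in the second moment. This gives
\begin{align*}
\EE\cN(\mathcal J)&=\sqrt N\int_{\mathcal J}\big(\varrho(t)+O(N^{-1/5})\big)dt,\\
\EE\cN(\mathcal J)\cN(\mathcal J')&=N\int_{\mathcal J\times\mathcal J'}\big(\varrho(t_1)\varrho(t_2)+O(N^{-1/5})\big)dt_1dt_2 .
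\end{align*}
The first formula holds for all intervals except the first one. The second holds for all squares at distance at least $\eta$ from $\Gamma$.

There are $O(1/\eta)$ other squares. By Lemma \ref{lem:apriori}(i) they contribute $O(N\eta\log^2N)=o(N)$ to the second moment, and the first interval contributes $o(\sqrt N)$ to the mean. Thus the first two moments of $\cN([0,u])/\sqrt N$ converge to $\int_0^u\varrho$ and to its square. This proves \eqref{eq:goal}.\qed

\section{Proof of Theorem \ref{thm:main} for polynomials and rational functions}\label{sec:rational}

We use two algebraic results.
\begin{itemize}
\item[(A)] (Bre\v sar and Vol\v ci\v c \cite[Section 2]{BV}.) A nonconstant noncommutative rational function attains, for every large $N$, an $N\times N$ matrix with $N$ distinct nonzero eigenvalues.
\item[(B)] (Vol\v ci\v c \cite[Theorem 3.2 and Corollary 4.1]{Vol}.) If a polynomial $f$ is not composite, then for all but finitely many $x$ and all large $N$, the polynomial $X\mapsto\det(x-f(X))$ is irreducible over $\CC$.
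\end{itemize}
Real tuples are Zariski dense. So (A) implies that $f(X)$ almost surely has simple spectrum.

\subsection{Linearization and its irreducible factors}

Put $B_i(x):=K_i+v_iu^T/(x-f(0))$. By \eqref{eq:real} and the Schur complement formula,
\begin{equation}\label{eq:linz}
\det(x-f(X))\,\det\Big(I-\sum_iK_i\otimes X_i\Big)=(x-f(0))^N\det\Big(I-\sum_iB_i(x)\otimes X_i\Big).
\end{equation}
Remove finitely many points from $\RR$. On each remaining interval choose an analytic semialgebraic basis in which all $B_i(x)$ are block triangular, with diagonal blocks $B_i^{(\nu)}(x)$ that have no nontrivial common real invariant subspace. Let $\bA^{(\nu)}:=(I,-B_1^{(\nu)},\dots,-B_g^{(\nu)})$. The last determinant in \eqref{eq:linz} is then $\prod_\nu\det L(\bA^{(\nu)}(x))$. We may assume that on each interval every $\bA^{(\nu)}$ is irreducible either everywhere or nowhere.

If it is not irreducible, the complexified space is $S\oplus\bar S$ for an invariant subspace $S$. The determinant of the block is then a product of two conjugate factors, so it is nonnegative for real $x$ and $X$. Its real zeros in $x$ have even multiplicity. By (A) there are almost surely none. For the same reason, different blocks almost surely have no common zero.

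If $\lambda(\bA^{(\nu)}(x))=1$, then by the Perron--Frobenius theorem $1$ is an eigenvalue of $\sum_iB_i^{(\nu)}\otimes B_i^{(\nu)}$. So $x$ is a zero of the rational function $\det(I-\sum_iB_i(x)\otimes B_i(x))$. This function is nonzero at $x=\infty$ by admissibility. Hence there are only finitely many such $x$.

\subsection{Proof of parts (i)--(iii)}

(i) Apply Theorem \ref{thm:pencil} to each irreducible block on each interval, and let $\varrho_f$ be the sum of the resulting densities. This gives the convergence and the integrability.

To see that $\varrho_f\ne0$, fix a large odd size. Choose a generic real tuple $X$ of this size with $\sum_i\|X_i\|_\op^2<1$. Then $f(X)$ has a simple real eigenvalue $x$. By (A), applied to the functions $f-x_0$, this eigenvalue avoids all removed points $x_0$.

So some irreducible block is singular at $(x,X)$. By the Cauchy--Schwarz inequality, for all $n$,
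\[
1\le\Big\|\Big(\sum_iB_i^{(\nu)}\otimes X_i\Big)^n\Big\|_\op^2\le\Tr\cS^n(I)\,\Big(\sum_i\|X_i\|_\op^2\Big)^n .
\]
Hence this block has $\lambda>1$ near $x$. The zero $x$ is isolated, so the tuples near $x$ are not all equivalent. By Lemma \ref{lem:var} the density of the block is not identically zero near $x$.

(ii) A block other than the $1\times1$ zero block is not jointly nilpotent, so some word in its matrices has nonzero trace. Take for $X_i$ the partial shifts along a cycle labelled by this word. This shows that the determinant of the block is a nonconstant polynomial in $X$ for large $N$.

By (B) and \eqref{eq:linz}, where the $K_i$ are now jointly nilpotent, there is exactly one such block $\bA(x)$, and it is irreducible. The triangular form extends holomorphically. The Fuglede--Kadison determinant is multiplicative and factorizes over triangular blocks. So near every real point outside a finite set,
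\[
2\tau(\log|z-f(c)|)=2\log|z-f(0)|+\varphi(\bA(z)).
\]
The Brown measure therefore has there the analytic density $\rho_f=\pi^{-1}\partial_z\partial_{\bar z}\varphi$, and $\varrho_f^2=\rho_f/2$.

(iii) A non-real eigenvalue $z$ of $f_0(X)$ with $\gamma(z)\in\RR$ would give the double eigenvalue $\gamma(z)=\gamma(\bar z)$ of $f(X)$. So almost surely $\gamma$ maps the real eigenvalues of $f_0(X)$ bijectively to those of $f(X)$.\qed

\section{Comparison with known results and predictions}\label{sec:examples}

\emph{Products.} For $f=x_1\cdots x_n$ the Brown density is $|z|^{2/n-2}/(\pi n)$ on the unit disc. Theorem \ref{thm:main} gives $\varrho_f(x)=|x|^{1/n-1}/\sqrt{2\pi n}$ on $[-1,1]$, with total mass $\sqrt{2n/\pi}$. This agrees with \cite{EKS} for $n=1$ and with \cite{Simm} for all $n$.

\medskip\noindent\emph{Products of spherical matrices.} The eigenvalues of $X_1X_2^{-1}\cdots X_{2n-1}X_{2n}^{-1}$ are the zeros of a cyclic bidiagonal $n\times n$ pencil. Its entries are $2n$ independent Ginibre matrices, one of which is multiplied by $x$. The pencil has $A_0=0$ and is irreducible for $x\ne0$. Lemma \ref{lem:pot} gives $\varphi=n\log(1+|z|^{2/n})-n$, so
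\[
\varrho(x)=\frac1{\sqrt{2\pi n}}\,\frac{|x|^{1/n-1}}{1+|x|^{2/n}},\qquad\int_\RR\varrho=\sqrt{\frac{\pi n}2}.
\]
This proves the shape predicted in \cite{Tar} and supplies its normalization. The case $n=1$ is in \cite{EKS}.

\medskip\noindent\emph{The commutator.} The matrix $X_1X_2-X_2X_1-z$ is a Schur complement of
\[
\begin{pmatrix}-z&X_1&X_2\\X_2&-1&0\\-X_1&0&-1\end{pmatrix}.
\]
For $|z|^2<2$ let $t:=(1+\sqrt{1+4|z|^2})/4$ and $P:=\diag(1,t,t)$. Then $T:=\cS(P)=\diag(2t,1,1)$, and $T^{-1/2}\bA P^{1/2}$ is balanced with $R=(1-t)\diag(2,1,1)$. Hence $\varphi=F(P,T)=\log(2/t)+4t-4$, and
\[
\rho_f(z)=\frac1{\pi\sqrt{1+4|z|^2}},\qquad|z|^2<2 .
\]
This density already has mass one, and \eqref{eq:comm} follows.

\appendix

\section{Second moments of Gaussian block determinants}\label{app}

We use the standard Grassmann duality for characteristic polynomials; see \cite{APS} for a single real Ginibre matrix. All signs $\pm$ below depend only on the dimensions.

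Let $B_0,\dots,B_g$ be complex $2M\times2M$ matrices. Let the $X_i$ be of size $n$, with independent real Gaussian entries of variance $1/N$. Take Grassmann vectors $\psi_a,\bar\psi_a$, $a\le n$, with $2M$ components each. Put $S:=\sum_a\psi_a\psi_a^T$ and $\bar S:=\sum_a\bar\psi_a\bar\psi_a^T$, and write $(S,S'):=\sum_{\mu,\nu}S_{\mu\nu}S'_{\mu\nu}$.

Let $\Omega$ be a complex skew-symmetric matrix with density proportional to $e^{-N\|\Omega\|^2/2}$, and let $\alpha:=\sum_{i\ge1}B_i\Omega B_i^T$. Then
\[
\EE\exp\Big(\sum_{i,a,b}(X_i)_{ab}\bar\psi_a^TB_i\psi_b\Big)=\exp\Big(-\frac1{2N}\Big(\bar S,\sum_{i\ge1}B_iSB_i^T\Big)\Big)=\EE\exp\Big(\frac{(\bar S,\alpha)-(S,\bar\Omega)}2\Big).
\]
The Berezin integral for the determinant now factorizes over $a$, and we obtain
\begin{equation}\label{eq:dual}
\EE\det\Big(B_0\otimes I_n+\sum_iB_i\otimes X_i\Big)=\pm\EE\,(\Pf\bM)^n,\qquad\bM:=\begin{pmatrix}\alpha&B_0\\-B_0^T&-\bar\Omega\end{pmatrix}.
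\end{equation}
If $s_1,\dots,s_{4M}$ are the singular values of $\bM$, then
\begin{equation}\label{eq:def}
\log|\Pf\bM|-\frac{\|\Omega\|^2}2=\frac{\|B_0\|^2}2-M-\frac{e(\Omega)}4,\qquad e(\Omega):=\|\Omega\|^2-\|\alpha\|^2+\sum_lh(s_l^2).
\end{equation}

\begin{lem}\label{lem:upper}
If a complex tuple of size $M$ satisfies $R>0$, $\cS(I)\le I$ and $\cS^*(R)\le R'$, then $\EE|\det L(\bA)|^2\le N^Ce^{N(\|A_0\|^2-M)}$.
\end{lem}

\begin{proof}
Replace $\bA$ by $R^{1/4}\bA R'^{-1/4}$. This changes neither $A_0$ nor $\det L$. With $\hat P:=R'^{1/2}$ and $\hat Q:=R^{1/2}$ we now have
\begin{equation}\label{eq:sym}
\cS(\hat P)\le\hat Q,\qquad\cS^*(\hat Q)\le\hat P .
\end{equation}
So the positive map $\cS^*\cS$ has spectral radius at most one, and $\cS$ is a contraction for the Hilbert--Schmidt norm. (This normalization is analogous to the saturated self-energy of \cite{AEK}.)

The same holds for the tuple $B_i:=A_i\oplus\bar A_i$. Since $B_i^T$ is obtained from $B_i^*$ by exchanging the two summands, $\|\alpha\|\le\|\Omega\|$ and $e(\Omega)\ge0$. Take $n=N$ in \eqref{eq:dual} and bound $N-1$ factors $|\Pf\bM|e^{-\|\Omega\|^2/2}$ by \eqref{eq:def}. The remaining factor has a bounded integral, and the normalizing constant of $\Omega$ is at most $N^C$.
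\end{proof}

\begin{lem}[Bordered determinants]\label{lem:border}
Let $\bA$ be as in Section \ref{sec:stab}, with $\kappa\ge(\log N)^{-a}$. Let $0\le N-n\le2M$, and let $L'$ be the pencil of $\bA$ in $n\times n$ matrices with variance $1/N$. For fixed $d$ let
\[
B=\begin{pmatrix}W&Y\\Y'&L'\end{pmatrix},
\]
where $W\in\RR^{d\times d}$ is deterministic. Assume that $Y$ consists of $n$ i.i.d.\ centred Gaussian blocks $Y_a\in\RR^{d\times M}$, and $Y'$ of $n$ i.i.d.\ centred Gaussian blocks $Y'_a\in\RR^{M\times d}$. Assume that $Y,Y',L'$ are independent, and that the entries of $Y,Y'$ have variance at most $v/N$, with $v\ge1$. Finally, assume that $\RR^d$ splits into $k$ parts for which $W,Y_a,Y_a'$ are block diagonal.

Then $\mathcal D_N:=\EE\det L'^2>0$, and
\[
\frac{\EE\det B^2}{\mathcal D_N}=\det\begin{pmatrix}\Sigma&W\\-W^T&\Sigma'\end{pmatrix}+\mathcal R(W),\qquad\Sigma:=N\EE Y_aY_a^T,\quad\Sigma':=N\EE Y_a'^TRY_a' .
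\]
Here $\mathcal R$ is a polynomial of degree at most two in each entry of $W$, with coefficients $O(v^CN^{-1/3})$.
\end{lem}

\begin{proof}
Pass to the normalization \eqref{eq:sym}, which now holds with equalities, and transform $Y,Y'$ accordingly. Then $\Sigma=N\EE Y_a\hat PY_a^T$ and $\Sigma'=N\EE Y_a'^T\hat QY_a'$. We use \eqref{eq:dual} with $B_i=A_i\otimes I_2$ and suppress factors $\otimes I_2$ from the notation. Thus $\alpha=\cS(\Omega)$. Let $\epsilon:=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and
\[
\mathcal O:=\Big\{\sum_je^{\mathrm i\vartheta_j}I_j\hat P\otimes\epsilon:\ \vartheta\in\RR^k\Big\}.
\]

\medskip\noindent\emph{Step 1: The saddle manifold.} At $\Omega=\hat P\otimes\epsilon$ we have $\alpha=\hat Q\otimes\epsilon$. Since $\hat QA_0=A_0\hat P$, it follows that $\bM^{-1}=-\bM$. Together with $\cS^*(\hat Q)=\hat P$, this shows that $e(\Omega)=0$ and that $\Omega$ is a critical point of the complex function $\log\Pf\bM-\|\Omega\|^2/2$. This function is invariant under the congruences by $\sum_je^{\mathrm i\vartheta_j/2}I_j$, so the same holds on all of $\mathcal O$. We claim that
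\begin{equation}\label{eq:egap}
e(\Omega)\ge c\kappa^C\dist(\Omega,\mathcal O)^2 .
\end{equation}
Since $e(\Omega)\ge\|\Omega\|^2/2-C$, we may assume that $\Omega$ is bounded.

Put $Z:=\Omega\hat P^{-1}$ and $Z':=\cS(\Omega)\hat Q^{-1}$. Expanding the squares gives
\begin{equation}\label{eq:KS}
\sum_{i\ge1}\|\hat Q^{1/2}(A_iZ-Z'A_i)\hat P^{1/2}\|^2=\|\hat P^{1/2}\Omega\hat P^{-1/2}\|^2-\|\hat Q^{1/2}\cS(\Omega)\hat Q^{-1/2}\|^2 .
\end{equation}
By the same identity for $\cS^*$, that map is also a contraction for these weighted norms. Hence, for an eigenvector $\cS^*\cS(\Omega)=\mu\Omega$, the right-hand side of \eqref{eq:KS} is at most $(1-\mu^2)\kappa^{-C}\|\Omega\|^2$. Expanding a general $\Omega$ in the finitely many eigenvectors, we see that the nonnegative form \eqref{eq:KS} is at most $C\kappa^{-C}(\|\Omega\|^2-\|\alpha\|^2)$.

Next, $\|\bM\bM^*-I\|^2\le Ce(\Omega)$. The upper right block of $\bM\bM^*$ is $A_0\Omega-\alpha A_0=(A_0Z-Z'A_0)\hat P$. Altogether $\|Z'\bA-\bA Z\|^2\le C\kappa^{-C}e(\Omega)$.

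By \eqref{eq:gap} and skew-symmetry, $\Omega$ is within $C\kappa^{-C}\sqrt{e(\Omega)}$ of $\sum_j\zeta_jI_j\hat P\otimes\epsilon$ for some $\zeta_j\in\CC$. The lower right block of $\bM\bM^*-I$ is $\bar\Omega\Omega^T-\hat P^2$. It shows that $|\zeta_j|=1$ up to an error of the same form. This proves \eqref{eq:egap}.

\medskip\noindent\emph{Step 2: The border.} To represent $\det B^2$ we add Grassmann vectors $\omega,\bar\omega$ with $2d$ components. The expectation over $Y$ and $Y'$ replaces $\bM$ by $\bM-\mathbf F$, where
\[
\mathbf F:=\diag\big(\EE\,Y_a'\omega\omega^TY_a'^T,\ \EE\,Y_a^T\bar\omega\bar\omega^TY_a\big).
\]
This matrix is nilpotent and has coefficients $O(v/N)$. By the binomial theorem,
\[
\EE\det B^2=\pm\EE\int e^{\bar\omega^TW\omega}\Pf(\bM-\mathbf F)^n\,d\omega\,d\bar\omega=\pm\EE\big[(\Pf\bM)^{n-2d}\,\Upsilon(\Omega,W)\big].
\]
Here $\Upsilon$ is a polynomial in $\Omega,\bar\Omega,W$ of bounded degree, with coefficients $O(v^C)$.

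At $\Omega=\hat P\otimes\epsilon$ the ratio $\Pf(\bM-\mathbf F)^n/(\Pf\bM)^n$ equals, up to $O(v^C/N)$,
\[
\exp\Big(-\frac N2\Tr\bM^{-1}\mathbf F\Big)=\exp\Big(\frac12\bar\omega^T(\Sigma\otimes\epsilon)\bar\omega-\frac12\omega^T(\Sigma'\otimes\epsilon)\omega\Big).
\]
Hence, up to a polynomial in $W$ with coefficients $O(v^C/N)$,
\[
\Upsilon=\pm\Pf\begin{pmatrix}\Sigma\otimes\epsilon&W\otimes I_2\\-W^T\otimes I_2&-\Sigma'\otimes\epsilon\end{pmatrix}=\pm\det\begin{pmatrix}\Sigma&W\\-W^T&\Sigma'\end{pmatrix}.
\]
The value is the same at every point of $\mathcal O$. Indeed, by block diagonality the phases can be absorbed into $\omega$ and $\bar\omega$.

\medskip\noindent\emph{Step 3: Laplace's method.} By \eqref{eq:def} and \eqref{eq:egap}, the region $\dist(\Omega,\mathcal O)>N^{-49/100}$ is negligible. In the remaining tube we expand $\log\Pf\bM-\|\Omega\|^2/2$ to second order in the normal coordinates, and replace $\Upsilon$ by its value on $\mathcal O$. The error, relative to the absolute Gaussian integral, is $O(v^C\kappa^{-C}N^{-47/100})$ in each coefficient.

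The Hessian is the same along $\mathcal O$. Its norm is bounded, and its real part is at most $-c\kappa^C$. So the modulus of the complex Gaussian integral is at least $c\kappa^C$ times the absolute integral.

The same calculation with $d=0$ gives $\mathcal D_N\ne0$, with the same Gaussian factor. Dividing proves the formula up to a sign, and the choice $Y=Y'=0$, $W=I$ shows that the sign is $+$. Both determinants in the statement have degree at most two in each entry of $W$, and hence so does $\mathcal R$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AEK} O.~H. Ajanki, L.~Erd\H os and T.~Kr\"uger. Stability of the matrix Dyson equation and random matrices with correlations. \emph{Probab. Theory Related Fields} 173:293--373, 2019.

\bibitem{APS} G.~Akemann, M.~J. Phillips and H.-J. Sommers. Characteristic polynomials in real Ginibre ensembles. \emph{J. Phys. A} 42:012001, 2009.

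\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F. Roy. \emph{Real Algebraic Geometry}. Springer, 1998.

\bibitem{BS} A.~Borodin and C.~D. Sinclair. The Ginibre ensemble of real random matrices and its scaling limits. \emph{Comm. Math. Phys.} 291:177--224, 2009.

\bibitem{BV} M.~Bre\v sar and J.~Vol\v ci\v c. Matrix evaluations of noncommutative rational functions and Waring problems. arXiv:2401.11564.

\bibitem{CGH} N.~A. Cook, A.~Guionnet and J.~Husson. Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 58, 2022.

\bibitem{EKS} A.~Edelman, E.~Kostlan and M.~Shub. How many eigenvalues of a random matrix are real? \emph{J. Amer. Math. Soc.} 7:247--267, 1994.

\bibitem{FS} W.~FitzGerald and N.~Simm. Fluctuations and correlations for products of real asymmetric random matrices. arXiv:2109.00322.

\bibitem{FI} P.~J. Forrester and J.~R. Ipsen. Real eigenvalue statistics for products of asymmetric real Gaussian matrices. \emph{Linear Algebra Appl.} 510:259--290, 2016.

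\bibitem{FN} P.~J. Forrester and T.~Nagao. Eigenvalue statistics of the real Ginibre ensemble. \emph{Phys. Rev. Lett.} 99:050603, 2007.

\bibitem{Fyo18} Y.~V. Fyodorov. On statistics of bi-orthogonal eigenvectors in real and complex Ginibre ensembles: combining partial Schur decomposition with supersymmetry. \emph{Comm. Math. Phys.} 363:579--603, 2018.

\bibitem{Fyo25} Y.~V. Fyodorov. Kac--Rice inspired approach to non-Hermitian random matrices. arXiv:2506.21058.

\bibitem{HT} U.~Haagerup and S.~Thorbj\o rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group. \emph{Ann. of Math.} 162:711--775, 2005.

\bibitem{Han} Y.~Han. Brown measure convergence for the spectrum of polynomials in Ginibre matrices. arXiv:2606.01664.

\bibitem{HMS} J.~W. Helton, T.~Mai and R.~Speicher. Applications of realizations (aka linearizations) to free probability. \emph{J. Funct. Anal.} 274:1--79, 2018.

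\bibitem{HRS} J.~W. Helton, R.~Rashidi Far and R.~Speicher. Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints. \emph{Int. Math. Res. Not.}, rnm086, 2007.

\bibitem{LMS} A.~Little, F.~Mezzadri and N.~Simm. On the number of real eigenvalues of a product of truncated orthogonal random matrices. arXiv:2102.08842.

\bibitem{MS} T.~Mai and R.~Speicher. Fuglede--Kadison determinants of matrix-valued semicircular elements. Preprint, 2024.

\bibitem{Osman} M.~Osman. Bulk universality for real matrices with independent and identically distributed entries. arXiv:2402.04071.

\bibitem{Simm} N.~Simm. On the real spectrum of a product of Gaussian random matrices. arXiv:1701.09176.

\bibitem{TV} T.~Tao and V.~Vu. Random matrices: universality of local spectral statistics of non-Hermitian matrices. \emph{Ann. Probab.} 43:782--874, 2015.

\bibitem{Tar} W.~Tarnowski. Real spectra of large real asymmetric random matrices. \emph{Phys. Rev. E} 105:L012104, 2022. arXiv:2104.02584.

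\bibitem{Vol} J.~Vol\v ci\v c. Free Bertini's theorem and applications. \emph{Proc. Amer. Math. Soc.} 148, 2020. arXiv:1908.08948.

\end{thebibliography}

\end{document}
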